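# Exact Lagrangian cobordism does not imply Hamiltonian isotopy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be the once-punctured torus. We construct infinitely many closed exact Lagrangian tori in the Weinstein manifold $\Sigma\times T^*S^1$. Any two are joined by an embedded exact Lagrangian cobordism, but no two are Hamiltonian isotopic. This disproves the Biran–Cornea conjecture on exact cobordisms. The tori are null-homologous, so they also disprove the regular Lagrangian conjecture for closed Lagrangians. We distinguish them by counting holomorphic curves of genus one.

## 1. Introduction

Datta [D] studies the rigidity of embedded Lagrangian cobordisms. She slices a Lagrangian surface in $\mathbb R^2\times T^*\mathbb R$ and constrains the areas of the regions that the slices cut out of $\mathbb R^2$. These regions are holomorphic discs. Her partial order rests on Gromov's theorem that $\mathbb R^2\times T^*S^1$ contains no closed exact Lagrangian.

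We add one handle to the plane. The area of a region of genus one turns out to be no obstruction to exactness. This settles two general rigidity problems.

### The two problems

An *exact cobordism* between closed exact Lagrangians $L,L'$ in a Liouville manifold $X$ is a properly embedded exact Lagrangian in $X\times T^*\mathbb R$ that agrees outside a compact set with
$$L\times(-\infty,-1]\ \cup\ L'\times[1,\infty).$$
The suspension of a Hamiltonian isotopy is an example.

**Conjecture (Biran–Cornea; see [Su]).** Every exact cobordism is Hamiltonian isotopic to a suspension. In particular, its ends are Hamiltonian isotopic.

The known results support this. Biran and Cornea [BC] showed that monotone cobordisms preserve Floer-theoretic invariants. Suárez [Su] proved that exact cobordisms are smoothly products, in high dimensions and under topological hypotheses. Barraud–Suárez [BS] and Tanaka [T] obtained related topological results. Flexible constructions such as Haug's [H] give cobordisms that are not exact.

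A closed exact Lagrangian $L$ in a Weinstein manifold $W^{2n}$ is *regular* if, up to deformation, $W$ is obtained from $D^*L$ by attaching Weinstein handles. These have index at most $n$, so regularity forces $H_n(L)\to H_n(W)$ to be injective, with any coefficients.

**Problem (Eliashberg–Ganatra–Lazarev [EGL], [E]).** Is every closed exact Lagrangian in a Weinstein manifold regular? Is it at least homologically nontrivial?

The affirmative answer is often called the regular Lagrangian conjecture. Non-regular Lagrangians were known when there is a concave end, namely caps [EM] and concordances [DG]. Exact tori were constructed in McDuff's Liouville domains [CLMM], but those domains are not Weinstein. To my knowledge, both the conjecture and the problem were open.

### Results

Give the once-punctured torus $\Sigma$ a complete finite-type Weinstein structure $\lambda_\Sigma$. Let $C\subset\Sigma$ be a compact subsurface of area $1$ whose complement is an annular neighbourhood of the puncture. Put
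$$X=\Sigma\times T^*S^1,\qquad T=\partial C\times S^1 .$$
The torus $T$ is Lagrangian but not exact.

**Theorem 1.** *There are embedded exact Lagrangian tori $L_k\subset X$, $k\in\mathbb Z$, with the following properties.*

*(a) Any two are joined by an exact cobordism diffeomorphic to $T^2\times\mathbb R$.*

*(b) If $k\ne l$, then $L_k$ and $L_l$ are not Hamiltonian isotopic.*

*(c) All are Lagrangian isotopic to $T$. The products $L_k\times S^1$ are all Hamiltonian isotopic in $X\times T^*S^1$.*

**Theorem 2.** *(a) For every closed connected manifold $N$ of positive dimension, $\Sigma\times T^*N$ contains an exact Lagrangian $S^1\times N$ that bounds an embedded copy of $C\times N$. Thus null-homologous, and hence non-regular, closed exact Lagrangians exist in Weinstein manifolds of every even dimension at least four.*

*(b) There is a Weinstein $8$-manifold with $c_1=0$ containing a null-homologous exact Lagrangian $S^1\times S^3$ with vanishing Maslov class.*

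The idea is that $\partial C$ is a commutator. We build an almost flat Hamiltonian connection over $C$ from three functions that almost satisfy the Heisenberg relations. Its boundary holonomy fixes the zero section but shifts its action, and the shift cancels the area of $C$. Coupling forms go back to Sternberg and Thurston. The relation between genus, commutators and small curvature appears in the work of Gromov, Polterovich and Entov on K-area; see [En].

## 2. The construction

On $T^*N$, with $n=\dim N$, write $\lambda_N=p\,dq$, $\omega_N=dp\wedge dq$ and $\{F,G\}=F_p\cdot G_q-F_q\cdot G_p$. Then
$$n\,dF\wedge dG\wedge\omega_N^{n-1}=\{F,G\}\,\omega_N^n. \tag{1}$$

Call a map $\gamma=(f_0,g_0):N\to\mathbb R^2$ *nonstationary* if $d\gamma$ is nowhere zero. For $N=S^1$ this means that $\gamma$ is an immersion. The condition $d\gamma=0$ has codimension $2n$. By jet transversality, nonstationary maps exist for all $n\ge1$, and for $n\geq2$ any two are homotopic through nonstationary maps.

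Fix a closed Riemannian manifold $N$ and a nonstationary map $\gamma$. Let $S$ be a surface without boundary, with an area form $\tau=d\lambda_S$. Let $\eta_1,\eta_2,\nu$ be compactly supported $1$-forms on $S$ such that
$$d\eta_1=d\eta_2=0,\qquad \rho:=\eta_1\wedge\eta_2-d\nu\ \ge 0. \tag{2}$$

Choose $\delta>0$ with $\delta|\eta_1\wedge\eta_2|\le\tau/4$. Choose a smooth function $\psi:[0,\infty)\to[0,1]$ that equals $1$ near $0$, is supported in $[0,1)$, and satisfies $|s\psi'(s)|\le\delta/2$. A sufficiently slow cutoff in $\log s$ has these properties.

Put $D=|df_0|^2+|dg_0|^2>0$. For small $r>0$, define compactly supported functions on $T^*N$:
$$
h=\psi(|p|/r),\qquad
f=\psi(r|p|)f_0-h\,\frac{\langle p,dg_0\rangle}{D},\qquad
g=\psi(r|p|)g_0+h\,\frac{\langle p,df_0\rangle}{D}. \tag{3}
$$

**Lemma 2.1.** *For small $r$ we have $|\{f,g\}+h|\le\delta$. Moreover, $\{f,h\}$ and $\{g,h\}$ are $O(1/r)$.*

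*Proof.* Compute at the centre of normal coordinates on $N$, where $\partial_q|p|=0$.

On $|p|\ge r$ we have $h=0$. The $p$-derivatives of $f,g$ are $O(r)$ and their $q$-derivatives are $O(1)$. Hence $\{f,g\}=O(r)$.

On $|p|\le r$ we have $\psi(r|p|)=1$, so $f_q=df_0+O(r)$ and $g_q=dg_0+O(r)$. With $s=|p|/r$ and $\hat p=p/|p|$,
$$
f_p=-\frac{\psi(s)\,dg_0+s\psi'(s)\langle\hat p,dg_0\rangle\hat p}{D},\qquad
g_p=\frac{\psi(s)\,df_0+s\psi'(s)\langle\hat p,df_0\rangle\hat p}{D}.
$$
Therefore
$$
\{f,g\}=-h-s\psi'(s)\,\frac{\langle\hat p,df_0\rangle^2+\langle\hat p,dg_0\rangle^2}{D}+O(r).
$$
The fraction lies in $[0,1]$, which gives the first claim. The second follows because $df,dg=O(1)$ and $dh=O(1/r)$ in this region. ∎

For $0<\varepsilon\le r^2$ and $t\in[0,1]$, define on $S\times T^*N$
$$
\Lambda_t=\lambda_N+\varepsilon t\,(f\eta_1+g\eta_2)+\varepsilon^2(\lambda_S-t^2h\nu),\qquad \Omega_t=d\Lambda_t. \tag{4}
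$$

**Lemma 2.2.** *For small $r$, all the forms $\Omega_t$ are symplectic.*

*Proof.* We have
$$
\Omega_t=\omega_N+\varepsilon t(df\wedge\eta_1+dg\wedge\eta_2)-\varepsilon^2t^2dh\wedge\nu+\varepsilon^2(\tau-t^2h\,d\nu).
$$
By (1), $\Omega_t^{n+1}=(n+1)\varepsilon^2\,\omega_N^n\wedge\Theta_t$, where
$$
\begin{aligned}
\Theta_t&=\tau-t^2h\,d\nu-t^2\{f,g\}\,\eta_1\wedge\eta_2+\varepsilon t^3\big(\{f,h\}\eta_1+\{g,h\}\eta_2\big)\wedge\nu\\
&=\tau+t^2h\rho-t^2\big(\{f,g\}+h\big)\,\eta_1\wedge\eta_2+O(\varepsilon/r).
\end{aligned}
$$
In the last line, the second term is nonnegative, the third has absolute value at most $\tau/4$, and the error is $O(r)$. Thus $\Theta_t\ge\tau/2$ for small $r$. ∎

The forms $\Lambda_t$ agree outside a compact set. Let $\Phi_t$ be the inverse of the flow of the Moser field $V_t$, defined by $\iota_{V_t}\Omega_t=-\dot\Lambda_t$. Then
$$\Phi_t^*\Lambda_0=\Lambda_t+dE_t$$
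for compactly supported functions $E_t$.

The dilation $m(z,q,p)=(z,q,\varepsilon^{-2}p)$ satisfies $m^*(\lambda_S+\lambda_N)=\varepsilon^{-2}\Lambda_0$. Set $\Psi_t=m\Phi_tm^{-1}$. On $S\times N$ the map $m$ is the identity and $h=1$. This proves the following.

**Proposition 2.3.** *Let $c\subset S$ be an embedded curve disjoint from the supports of $\eta_1,\eta_2$. On $c\times N$,*
$$\Psi_t^*(\lambda_S+\lambda_N)=\lambda_S-t^2\nu+\varepsilon^{-2}dE_t. \tag{5}$$
*In particular, $\Psi_t(c\times N)$ is a Lagrangian isotopy for the product symplectic form.*

## 3. Exact Lagrangians and cobordisms

Take $S=\Sigma$. Choose simple closed curves $c_1,c_2\subset\operatorname{int}C$ with $c_1\cdot c_2=1$. Choose closed forms $\eta_1,\eta_2$ supported in $\operatorname{int}C$ with $\int_{c_i}\eta_j=\delta_{ij}$. Then $\int_C\eta_1\wedge\eta_2=1$.

Let $\rho\ge0$ be a $2$-form of integral $1$ with compact support in $\Sigma\setminus C$. The form $\eta_1\wedge\eta_2-\rho$ has integral zero, so it has a compactly supported primitive $\nu$. Thus (2) holds, and
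$$\int_{\partial C}\nu=1=\int_{\partial C}\lambda_\Sigma .$$
By (5),
$$L_\gamma:=\Psi_1(\partial C\times N)$$
is an exact Lagrangian. It bounds $\Psi_1(C\times N)$. **This proves Theorem 2(a).** For non-orientable $N$, homology is taken mod $2$.

The construction is smooth in $(\gamma,r,\varepsilon)$, and the required smallness of $r$ is uniform on compact families of $\gamma$. An isotopy through closed exact Lagrangians extends to a compactly supported Hamiltonian isotopy. So the Hamiltonian isotopy class of $L_\gamma$ is independent of $r$ and $\varepsilon$, and is unchanged by nonstationary homotopies of $\gamma$.

For $k\in\mathbb Z$, choose an immersion $\gamma_k:S^1\to\mathbb R^2$ of rotation number $k$, and put $L_k=L_{\gamma_k}$. By the Whitney–Graustein theorem, its Hamiltonian isotopy class depends only on $k$.

**Lemma 3.1.** *Suppose that on a Riemannian product open set $S^1\times U\subset N$, the map $\gamma$ is pulled back from $S^1$. Regard $U$ as the zero section of $T^*U$. Then on $X\times U$, the isotopy $\Psi_t$ is the product of the isotopy constructed for $S^1$ with $\mathrm{id}_U$.*

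*Proof.* Along $X\times U$, the functions (3) equal their counterparts for $S^1$, and their derivatives in all $T^*U$ directions vanish. So along $X\times U$ the form $\Omega_t$ splits as a product and $\dot\Lambda_t$ is pulled back from $X$. The Moser field is therefore tangent to each $X\times\{u\}$, and there it equals the Moser field for $S^1$. ∎

**Proof of Theorem 1(a).** Take $N=S^1\times\mathbb R$ with the flat metric. Choose $\Gamma:N\to\mathbb R^2$ with $\Gamma(q,s)=\gamma_k(q)$ for $s\le-1$ and $\Gamma(q,s)=\gamma_l(q)$ for $s\ge1$. Since $d\Gamma=0$ has codimension four, we may take $\Gamma$ nonstationary.

The data are translation invariant on both ends. Hence the estimates of Section 2 hold uniformly, and the Moser field is bounded and so complete. By (5), $\Psi_1(\partial C\times N)$ is a properly embedded exact Lagrangian $T^2\times\mathbb R$ in $X\times T^*\mathbb R$.

By Lemma 3.1, it is a cobordism from $L_{\gamma_k}$ to $L_{\gamma_l}$, both constructed with the current $r,\varepsilon$. Attaching suspensions at the ends accounts for any change in these parameters. ∎

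**Proof of Theorem 1(c).** The first assertion is Proposition 2.3. By Lemma 3.1, $L_k\times S^1=L_{\gamma_k\circ\mathrm{pr}}$, where $\mathrm{pr}:T^2\to S^1$ is the first projection. Any two nonstationary maps on $T^2$ are homotopic through nonstationary maps. ∎

## 4. A genus-one invariant

From now until Section 6, $N=S^1=\mathbb R/2\pi\mathbb Z$. Fix $\varepsilon$, so that $\Lambda_0=p\,dq+\varepsilon^2\lambda_\Sigma$.

Call a pair $(\Omega,L)$ *admissible* if:

- $\Omega=d\Lambda$ is symplectic on $X$, with $\Lambda=\Lambda_0$ outside a compact set;
- $L$ is a torus smoothly isotopic to $T$, and $\Lambda|_L$ is exact.

Give $\Sigma$ the complex structure $j$ of a punctured elliptic curve. The coordinate $w=e^{p+iq}$ embeds $X$ in $Y=\Sigma\times\mathbb C$. We use $\Omega$-tame almost complex structures $J$ that equal $j\oplus i$ outside a compact subset of $X$. They form a nonempty path-connected space, and each extends to $Y$.

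### The configuration space

Fix $z_0\in\partial C$. Let $\mathcal B$ be the Banach manifold of $W^{1,4}$ maps
$$u=(u_1,w):(C,\partial C)\to(Y,L)$$
such that $u_1:C\to\Sigma$ is homotopic to the inclusion and $w|_{\partial C}$ has winding number one. Put $e(u)=\arg w(z_0)\in S^1$.

**Lemma 4.1.** *The space $\mathcal B$ is connected, and $e$ induces an isomorphism on $\pi_1$. Every $u\in\mathcal B$ is injective on $\pi_1$, and sends no essential arc of $(C,\partial C)$ to a path homotopic into $L$ relative to its endpoints.*

*Proof.* By an ambient isotopy we may assume $L=T$. Then $\mathcal B=\mathcal B_1\times\mathcal B_2$, according to the two components of $u$. Since $\mathbb C$ is contractible, $e:\mathcal B_2\to S^1$ is a homotopy equivalence.

An element of $\mathcal B_1$ has degree one on $\partial C$, so it can be deformed to be the identity there. It then acts on the free group $\pi_1(C,z_0)$ by an inner automorphism fixing the boundary word. Such an automorphism is conjugation by a power of that word, and can be undone by rotating the boundary. As $\Sigma$ is aspherical, $\mathcal B_1$ is connected.

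For a loop in $\mathcal B_1$, the track of $z_0$ is central in $\pi_1\Sigma$. It is therefore trivial in $\pi_1\Sigma$, and hence in $\pi_1\partial C$. So the loop can be made constant on $\partial C$, and it then contracts by asphericity.

The last two assertions are homotopy invariant, and they hold when $u_1$ is the inclusion. ∎

Let $\mathcal T\cong\mathbb R^3$ be the Teichmüller space of $C$. By [ES] there is a smooth global slice $(j_x)_{x\in\mathcal T}$ of complex structures on $C$. Choose it with $j_{x_0}=j|_C$. Define
$$\mathcal M(J)=\{(x,u)\in\mathcal T\times\mathcal B:\ \bar\partial_{j_x,J}u=0\}.$$

**Lemma 4.2.** *For an admissible pair, $\mathcal M(J)$ is compact. The same holds for the parametrized space over a smooth path of such $J$, all standard outside one compact set.*

*Proof.* **Images.** Near the puncture of $\Sigma$, the component $u_1$ is holomorphic. Where $|w|$ is large, $w$ is holomorphic. The maximum principle confines all the curves to one compact subset of $Y$.

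**Area.** Choose $R>0$ so that $L$, and all points where $J$ or $\Lambda$ is nonstandard, lie in $\{p>-R\}$. Choose $A>R$ and a function $\chi$ with $\chi'>0$, such that $\chi(p)=p+A$ for $p\ge-R$ and $\chi(p)=e^{2p}$ for $p\ll0$. The form
$$\bar\Lambda=\Lambda+(\chi(p)-p)\,dq$$
extends smoothly to $Y$, and $d\bar\Lambda$ tames $J$.

Since $\Lambda|_L$ is exact, a surface with boundary on $L$ has area $2\pi A$ times the winding number of $w$ along its boundary. So our curves have area $2\pi A$, and every nonconstant holomorphic disc on $L$ has at least this area. There are no nonconstant holomorphic spheres.

**Domains.** Consider a sequence of solutions $(x_n,u_n)$. By Lemma 4.1, the images of noncontractible loops and of essential arcs have length bounded below by a positive constant. The length–area inequality then bounds the moduli of annuli around such loops and of strips around such arcs.

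Give the double of $(C,j_{x_n})$ its hyperbolic metric. A sufficiently short closed geodesic is equal to or disjoint from its mirror image. Up to reflection, it is thus a loop in $C$, possibly $\partial C$, or the double of an essential arc. The collar lemma and the modulus bounds exclude arbitrarily short geodesics. By Mumford compactness, after passing to a subsequence, there are diffeomorphisms $\varphi_n$ of $C$ such that $\varphi_n^*j_{x_n}$ converges smoothly.

**Maps.** Apply convergence modulo bubbling [MS, §4.6] to $u_n\circ\varphi_n$. A disc bubble would absorb all the area. The maps would then converge to a constant on compact subsets of $\operatorname{int}C$, contradicting the lower length bound. So a subsequence converges smoothly.

The maps $u_n\circ\varphi_n$ are now eventually homotopic to one another. Projecting to $\Sigma$ shows that the $\varphi_n$ are eventually homotopic, and hence isotopic. So $x_n$ converges in $\mathcal T$. Repeating the bubbling argument without reparametrization gives a convergent subsequence of $(x_n,u_n)$. ∎

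### The count

We use the standard Euler number of a smooth index-zero Fredholm section with compact zero set and oriented determinant line; see [Br]. It is the signed number of zeros of a small transverse perturbation. It has two properties that we need.

- **Homotopy.** It is invariant under homotopies whose total zero set is compact.
- **Reduction.** If the image of the section in a quotient bundle is transverse to zero, the Euler number equals that of the remaining section on that zero locus.

For a map from an oriented $d$-manifold to $\mathbb R^d$, it is the degree at $0$.

Let $\widetilde{\mathcal B}$ be the universal cover of $\mathcal B$, and let $\tilde e:\widetilde{\mathcal B}\to\mathbb R$ lift $e$. On $\mathcal T\times\widetilde{\mathcal B}$ consider the section
$$(x,u)\longmapsto\big(\bar\partial_{j_x,J}u,\ \tilde e(u)\big). \tag{6}$$
The Maslov index of $u$ is $-2+2=0$, where $-2$ comes from $(TC,T\partial C)$ and $2$ from the $w$-direction. Since $C$ has Euler characteristic $-1$, Riemann–Roch gives index $-2$ for a fixed domain. Hence (6) has index $-2+3-1=0$.

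Its zero set is homeomorphic to $\mathcal M(J)\cap\{e=0\}$, which is compact. Its determinant line is orientable because the base is simply connected. Define $I(\Omega,L)$ to be the absolute value of its Euler number.

**Proposition 4.3.** *The number $I(\Omega,L)$ is independent of $J$. If $\phi_s$ is a compactly supported smooth isotopy of $X$ starting at the identity, then*
$$I(\phi_1^*\Omega,\phi_1^{-1}L)=I(\Omega,L).$$
*In particular, $I$ is invariant under Hamiltonian isotopies of $L$.*

*Proof.* Independence of $J$ follows from Lemma 4.2 and homotopy invariance.

Composition with $\phi_1$ identifies the problem for $(\phi_1^*J,\phi_1^{-1}L)$ with the problem for $(J,L)$, except that $e$ is replaced by $e_1$, where
$$e_s(u)=q\big(\phi_s^{-1}(u(z_0))\big).$$
The maps $e_s$ give a homotopy of sections. Its zero set is homeomorphic to a closed subset of $[0,1]\times\mathcal M(J)$, and so is compact. ∎

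## 5. Computing the invariant

**Proposition 5.1.** *Let $\gamma:S^1\to\mathbb R^2$ be an immersion of rotation number $k$, and fix a small $r$. For all sufficiently small $\varepsilon$, the form $\Omega_1$ of (4) satisfies*
$$I(\Omega_1,T)=|k+1|.$$

*Proof.* **Step 1: reduction to a scalar equation.** Let $J$ be $i$ on the fibres of $X\to\Sigma$, and the lift of $j$ on their $\Omega_1$-orthogonal complements. It is tame because $\Theta_1>0$, and it is standard outside a compact set. The projection to $\Sigma$ is holomorphic.

Suppose $u_1\in\mathcal B_1$ is $(j_x,j)$-holomorphic. It has degree zero over $\Sigma\setminus C$ and degree one over $\operatorname{int}C$. So it is a biholomorphism onto $C$, homotopic to the identity. This forces $x=x_0$ and $u_1=\mathrm{id}$. The linearization in $(x,u_1)$ is an isomorphism there, since $(j_x)$ is a Teichmüller slice and $C$ has no infinitesimal automorphisms.

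By reduction, it remains to count graphs of functions in the contractible Banach manifold
$$\mathcal P=\{w\in W^{1,4}(C,\mathbb C):\ |w|=1\text{ on }\partial C,\ \deg w|_{\partial C}=1,\ w(z_0)=1\}.$$

For a function $H(p,q)$, put $Z_H=H_q-iH_p$. In the coordinate $p+iq$, this is the vector field with $\iota_{Z_H}(dp\wedge dq)=dH$. By (4), the horizontal lift of $v\in T\Sigma$ has vertical part
$$\varepsilon\big(Z_f\eta_1(v)+Z_g\eta_2(v)-\varepsilon Z_h\nu(v)\big).$$
So the graph of $w$ is holomorphic exactly when
$$
\bar\partial w=\varepsilon\,\beta_\varepsilon(w)\,w,\qquad
\beta_\varepsilon(w)=\big(Z_f(w)\eta_1+Z_g(w)\eta_2-\varepsilon Z_h(w)\nu\big)^{0,1}. \tag{7}
$$
The functions $Z_f,Z_g,Z_h$ have compact support in $\mathbb C^*$. Hence there is a constant $K$, independent of $w$ and of $\varepsilon\le1$, such that pointwise
$$|\beta_\varepsilon(w)|\le K,\qquad |\beta_\varepsilon(we^\xi)-\beta_\varepsilon(we^{\xi'})|\le K|\xi-\xi'|. \tag{8}$$

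**Step 2: a linear problem.** For $a\in\mathbb R^2$ write $\alpha_a=a_1\eta_1+a_2\eta_2$. Let
$$\mathcal V=\{\xi\in W^{1,4}(C,\mathbb C):\ \operatorname{Re}\xi|_{\partial C}=0,\ \xi(z_0)=0\}.$$
Suppose $\xi\in\mathcal V$ and $\vartheta=d\xi-\alpha_a+i\alpha_b$ has type $(1,0)$. By Stokes' theorem,
$$0\le\int_C\operatorname{Re}\vartheta\wedge\operatorname{Im}\vartheta=-\det(a,b), \tag{9}$$
and equality forces $\vartheta=0$.

The operator
$$\mathcal V\oplus\mathbb R^2\to L^4(C,\Lambda^{0,1}),\qquad(\xi,b)\mapsto\bar\partial\xi+i\alpha_b^{0,1}$$
has index $-1-1+2=0$. On its kernel, (9) with $a=0$ gives $d\xi=-i\alpha_b$, so $b=0$ and $\xi=0$. It is therefore invertible. Denote its inverse by $Q$, and the $\mathbb R^2$-component of $Q$ by $\Pi$.

For the constant function $e^{iq}$, define
$$\ell(q)=\Pi\beta_0(e^{iq})\in\mathbb R^2 .$$
By (3), on $p=0$ we have $Z_f=f_0'+ig_0'/D$ and $Z_g=g_0'-if_0'/D$. Thus
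$$\beta_0(e^{iq})=(\alpha_{\gamma'(q)}+i\alpha_{v(q)})^{0,1},\qquad v=(g_0',-f_0')/D .$$
Applying (9) with $a=\gamma'$ and $b=\ell-v$ gives
$$\det(\gamma',\ell)\le\det(\gamma',v)=-1.$$
So $\ell$ is never a real multiple of $\gamma'$. Consequently
$$\ell\text{ is nowhere zero and has winding number }k. \tag{10}$$

**Step 3: the unperturbed solutions.** Add a parameter $a\in\mathbb R^2$, and set
$$\mathcal F_\varepsilon(w,a)=\bar\partial w+i\alpha_a^{0,1}w-\varepsilon\beta_\varepsilon(w)w,\qquad \mathcal S_\varepsilon=\mathcal F_\varepsilon^{-1}(0)\subset\mathcal P\times\mathbb R^2.$$
This problem has index $2$. Equation (7) is its restriction to $a=0$.

Let $(B,a)\in\mathcal S_0$. Locally, $B$ is a holomorphic function times a function of modulus one. By the argument principle it has exactly one zero $\zeta$, which is simple. Hence $\log|B|$ is the Dirichlet Green function $G_\zeta$, with singularity $\log|z-\zeta|$.

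The linearization of $\mathcal F_0$ sends $(B\xi,b)$ to $B(\bar\partial\xi+i\alpha_b^{0,1})$. By Step 2, its range contains the dense subspace $B\cdot L^4$. The range is also closed, so the linearization is onto. Thus $\mathcal S_0$ is a transversely cut out surface.

With the convention $*dx=dy$, we have
$$dB/B=dG_\zeta+i(*dG_\zeta-\alpha_a). \tag{11}$$
Conversely, (11) and $B(z_0)=1$ determine a solution whenever $*dG_\zeta-\alpha_a$ has all its periods in $2\pi\mathbb Z$. Define
$$\mathcal A:\operatorname{int}C\to(\mathbb R/2\pi\mathbb Z)^2,\qquad \mathcal A(\zeta)=\Big(\int_{c_1}*dG_\zeta,\ \int_{c_2}*dG_\zeta\Big),$$
using representatives of $c_1,c_2$ that avoid $\zeta$. Then $(B,a)\mapsto(\zeta,a)$ is a continuous bijection of surfaces, and hence a homeomorphism,
$$\mathcal S_0\cong\{(\zeta,a):a\equiv\mathcal A(\zeta)\bmod 2\pi\mathbb Z^2\}. \tag{12}$$

As $\zeta\to\partial C$, the function $G_\zeta$ tends to zero in $C^\infty_{\rm loc}(\operatorname{int}C)$. So $\mathcal A$ extends continuously to the torus $C/\partial C$, with $\mathcal A(\partial C)=0$.

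The real period over a fixed $c_i$ jumps by $2\pi$, with the sign of the crossing, when $\zeta$ crosses $c_i$. Thus $\mathcal A$ acts on first homology by $\pm\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. It follows that $\mathcal A$ has degree $1$ and that the covering (12) of $\operatorname{int}C$ is connected. Orient $\mathcal S_0$ by $\zeta$.

**Step 4: the perturbed solutions.** For $(B,a)\in\mathcal P\times\mathbb R^2$, consider the equation
$$(\xi,b)=\varepsilon\,Q\beta_\varepsilon(Be^\xi).$$
By (8) and the embedding $W^{1,4}\subset C^0$, this is a contraction for small $\varepsilon$, uniformly in $B$. Its unique solution depends smoothly on $B$, and uniformly in $B$ it satisfies
$$\|\xi\|_{C^0}=O(\varepsilon),\qquad b=\varepsilon\,\Pi\beta_0(B)+O(\varepsilon^2). \tag{13}$$

The map $(B,a)\mapsto(Be^\xi,a+b)$ is a diffeomorphism of $\mathcal P\times\mathbb R^2$. Its inverse is $(w,a')\mapsto(we^{-\xi},a'-b)$, where $(\xi,b)=\varepsilon Q\beta_\varepsilon(w)$. Substitution gives
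$$\mathcal F_\varepsilon(Be^\xi,a+b)=e^\xi\,\mathcal F_0(B,a).$$
So $\mathcal S_\varepsilon$ is transversely cut out and is identified with $\mathcal S_0$.

Apply reduction to the section $(\mathcal F_\varepsilon(w,a),a)$ in both ways. Imposing $a=0$ first gives (7). Imposing $\mathcal F_\varepsilon=0$ first gives the map
$$P:\mathcal S_0\to\mathbb R^2,\qquad P(B,a)=a+b(B).$$
Since $\mathcal S_0$ is connected, its induced orientation agrees with ours up to one overall sign. Therefore
$$I(\Omega_1,T)=|\deg(P,0)|.$$

**Step 5: the degree.** Let $U_d$ be a collar of $\partial C$ of small width $d$, disjoint from the supports of the $\eta_i$. Its preimage in $\mathcal S_0$ consists of annuli indexed by the lattice $2\pi\mathbb Z^2$. On each annulus, $a$ is close to the corresponding lattice point. Call the annulus indexed by $0$ *central*, and write $B_\zeta$ for its solutions.

Fix an interior point $z_1$ outside the collar, and put $\varphi(\zeta)=\arg B_\zeta(z_1)$. On the central annulus, $a\to0$ as $\zeta\to\partial C$. By (11), also $B_\zeta-e^{i\varphi(\zeta)}\to0$, uniformly on the supports of the $\eta_i$.

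Fix $\varepsilon$ so small that $|b|<1/4$ and the error term for $b$ in (13) is less than $\frac\varepsilon4\min|\ell|$. Then take $d$ so small that $a$ is within $1/4$ of the lattice over $\overline{U_d}\cap\operatorname{int}C$, and such that on the central annulus, including its inner boundary,
$$|P-\varepsilon\,\ell(\varphi(\zeta))|<\tfrac\varepsilon2\min|\ell|. \tag{14}$$
All zeros of $P$ now lie in the part $\mathcal S'$ of $\mathcal S_0$ over $C\setminus U_d$. The map $P$ is proper on $\mathcal S'$, because $a$ is proper and $b$ is bounded.

Let $\zeta(\theta)$ traverse $\partial(C\setminus U_d)$ positively. We claim that $\varphi(\zeta(\theta))$ has degree $+1$.

Choose an arc $y(s)$, $0\le s\le1$, from $z_0$ to $z_1$ that crosses this loop once, transversally. The map
$$(\theta,s)\mapsto B_{\zeta(\theta)}(y(s))$$
equals $1$ at $s=0$ and has exactly one zero. Near that zero it is a nonvanishing factor times $y(s)-\zeta(\theta)$. The pair $(\zeta',y')$ is positively oriented, so the zero has index $-1$. This index is the winding number at $s=0$ minus the winding number at $s=1$. The claim follows.

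By (10) and (14), the image under $P$ of the central boundary circle of $\mathcal S'$ winds $k$ times around $0$. It does not wind around $a_*=(1,0)$. The images of the other boundary circles lie within $1/2$ of nonzero lattice points, so they wind around neither point. Hence
$$\deg(P,0)=\deg(P,a_*)+k.$$
The proper homotopy $a+sb$, $0\le s\le 1$, avoids $a_*$ on $\partial\mathcal S'$. So $\deg(P,a_*)=\deg\mathcal A=1$, and $\deg(P,0)=k+1$. ∎

**Proof of Theorem 1(b).** Suppose $L_k$ and $L_l$ are Hamiltonian isotopic. By Section 3, we may construct both using the same $r$ and the same arbitrarily small $\varepsilon$. Then $m^{-1}L_k$ and $m^{-1}L_l$ are Hamiltonian isotopic for $\Omega_0$.

We have $m^{-1}L_k=\Phi_1(T)$ and $\Phi_1^*\Omega_0=\Omega_1$. Propositions 4.3 and 5.1 give
$$I(\Omega_0,m^{-1}L_k)=|k+1|,$$
and likewise for $l$. Hence $|k+1|=|l+1|$.

The construction is natural under isometries of $N$. So the symplectomorphism $(z,q,p)\mapsto(z,-q,-p)$ takes the Hamiltonian isotopy class of $L_k$ to that of $L_{-k}$. Thus $L_{-k}$ and $L_{-l}$ are also Hamiltonian isotopic, which gives $|1-k|=|1-l|$. The two equalities imply $k=l$. ∎

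## 6. An example with vanishing Maslov class

We prove Theorem 2(b). Let $\widehat C$ be $C$ with an outer collar added. Choose an arc from a point $z_*\in\operatorname{int}C$ to $\partial\widehat C$ that crosses $\partial C$ once. Let $\Delta$ be a thin closed neighbourhood of this arc.

Take the standard exact Lefschetz fibration over $\widehat C$ with fibre $T^*S^3$ and one critical point, lying over $z_*$, whose vanishing cycle is the zero section. It is obtained by pasting the $O(4)$-invariant model based on $\sum x_i^2:\mathbb C^4\to\mathbb C$ to the product fibration over $\widehat C\setminus\Delta$; see [Se, §1].

Its completion $W$ is the Weinstein manifold obtained from $\widehat C\times D^*S^3$ by attaching one critical handle; see [GP]. In particular $H_2(W)=0$ and $H^2(W)=0$, so $c_1(W)=0$.

**Homology.** Parallel transport preserves the $O(4)$ moment map, and hence the zero sections of the fibres. In the local model these are the spheres $\sqrt z\,S^3$. Their monodromy is the antipodal map of $S^3$, which is isotopic to the identity.

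Their union over $C$ is therefore an oriented compact $5$-manifold with one conical point. Its boundary is a Lagrangian $K\cong S^1\times S^3$ lying over $\partial C$. Thus $[K]=0$ in $H_4(W;\mathbb Z)$.

**Maslov class.** The group $H_2(W,K)\cong\mathbb Z$ is generated by a section over $C$. If $C$ were a disc, $K$ would be the model
$$\{e^{i\theta/2}x:\ x\in S^3\}\subset\mathbb C^4.$$
Its tangent planes are $e^{i\theta/2}(i\mathbb Rx\oplus x^\perp)$, with squared determinant $-e^{4i\theta}$. So the section would have Maslov index $4$.

Insert the handle of $C$ in the product region, where the section may be taken constant. This lowers the Euler characteristic of the base by $2$, and hence the Maslov index by $4$. So $K$ has vanishing Maslov class.

**Exactness.** Let $A$ be the symplectic area of this section. After adding area to the base, we may assume $A>0$.

On the connected surface $S=\operatorname{int}\widehat C\setminus\Delta$, choose closed forms $\eta_1,\eta_2$ compactly supported in $\operatorname{int}C\setminus\Delta$, with $\int\eta_1\wedge\eta_2=A$. Choose $\rho\ge0$ of integral $A$, compactly supported in $S\setminus C$. Let $\nu$ be a compactly supported primitive of $\eta_1\wedge\eta_2-\rho$ on $S$. Then $\int_{\partial C}\nu=A$.

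Apply Proposition 2.3 with $N=S^3$ and $c=\partial C\setminus\Delta$, and extend $\Psi_t$ by the identity to $W$. Then $\Psi_t(K)$ is a Lagrangian isotopy. By (5), its period on the generator of $H_1(K)$ is $(1-t^2)A$. So $\Psi_1(K)$ is exact, null-homologous, and has vanishing Maslov class. ∎

**Scope.** The tori of Theorem 1 satisfy $\pi_2(X,L_k)=0$, but they have Maslov index $-2$ on the genus-one class of $C$. So Theorem 1 does not decide the Biran–Cornea conjecture restricted to $\mathbb Z$-graded Lagrangians. Theorem 2 does not decide regularity in cotangent bundles or for fillings in the standard ball.

## References

Bibliographic details are from memory.

- [BC] P. Biran, O. Cornea, *Lagrangian cobordism I*, J. Amer. Math. Soc. 26 (2013); *Lagrangian cobordism and Fukaya categories*, Geom. Funct. Anal. 24 (2014).
- [Br] R. Brussee, *The canonical class and the $C^\infty$ properties of Kähler surfaces*, New York J. Math. 2 (1996).
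- [BS] J.-F. Barraud, L. S. Suárez, *The fundamental group of a rigid Lagrangian cobordism*, Ann. Math. Québec 43 (2019).
- [CLMM] K. Cieliebak, O. Lazarev, T. Massoni, A. Moreno, *Floer theory of Anosov flows in dimension three*, arXiv (2022).
- [D] I. Datta, *Lagrangian cobordisms between enriched knot diagrams*, arXiv:2112.10015.
- [DG] G. Dimitroglou Rizell, R. Golovko, *Instability of Legendrian knottedness, and non-regular Lagrangian concordances of knots*, arXiv (2024).
- [E] Y. Eliashberg, *Weinstein manifolds revisited*, Proc. Sympos. Pure Math. 99 (2018).
- [EGL] Y. Eliashberg, S. Ganatra, O. Lazarev, *Flexible Lagrangians*, Int. Math. Res. Not. (2020).
- [EM] Y. Eliashberg, E. Murphy, *Lagrangian caps*, Geom. Funct. Anal. 23 (2013).
- [En] M. Entov, *Commutator length of symplectomorphisms*, Comment. Math. Helv. 79 (2004).
- [ES] C. Earle, A. Schatz, *Teichmüller theory for surfaces with boundary*, J. Differential Geom. 4 (1970).
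- [GP] E. Giroux, J. Pardon, *Existence of Lefschetz fibrations on Stein and Weinstein domains*, Geom. Topol. 21 (2017).
- [H] L. Haug, *Lagrangian antisurgery*, Math. Res. Lett. 27 (2020).
- [MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.
- [Se] P. Seidel, *A long exact sequence for symplectic Floer cohomology*, Topology 42 (2003).
- [Su] L. S. Suárez, *Exact Lagrangian cobordism and pseudo-isotopy*, Internat. J. Math. 28 (2017).
- [T] H. L. Tanaka, *In simply-connected cotangent bundles, exact Lagrangian cobordisms are h-cobordisms*, arXiv preprint.
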